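\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\covol}{covol}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Embeddings of lattice von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
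\subjclass[2020]{22E40, 46L10, 46L55}

\begin{document}
\begin{abstract}
For \(n\ge 3\), we determine all embeddings of the von Neumann algebra of a lattice in \(\PSL_n(\R)\) into amplifications of the von Neumann algebra of any discrete subgroup of \(\PGL_n(\R)\). In particular, every unital endomorphism of \(L(\PSL_n(\Z))\) is an automorphism.
\end{abstract}
\maketitle

\section{Introduction}

Let \(\Gamma\) and \(\Lambda\) be countable groups. An embedding of \(\Gamma\) into \(\Lambda\) lets the two groups act on \(\ell^2(\Lambda)\) from opposite sides. If we keep the commuting actions and forget the basis they permute, we obtain a much softer way for one group to sit inside another.

\begin{definition}
A \emph{right finite correspondence} from \(\Gamma\) to \(\Lambda\) is a unitary representation \(\cH\) of \(\Gamma\times\Lambda\) whose restriction to \(\Lambda\) is contained in \(\ell^2(\Lambda)^k\) for some finite \(k\). It is \emph{weakly mixing} if its restriction to \(\Gamma\) has no nonzero finite dimensional subrepresentation.
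\end{definition}

In terms of the group von Neumann algebra \(L(\Lambda)\), such a correspondence is a homomorphism from \(\Gamma\) to the unitary group of a corner \(pM_k(L(\Lambda))p\). The unnormalized trace of \(p\) is the von Neumann dimension \(\dim_\Lambda\cH\). If \(\Gamma\) is infinite, every embedding of \(L(\Gamma)\) into such a corner gives a weakly mixing correspondence. Here embeddings are unital and normal, but they may have infinite index.

We will find all these correspondences when \(\Gamma\) is a lattice in \(\PSL_n(\R)\) with \(n\ge3\) and \(\Lambda\) is an arbitrary discrete subgroup of \(\PGL_n(\R)\). There is one evident construction.

\begin{definition}
Let \(\delta\) be a continuous automorphism of \(\PSL_n(\R)\) such that \(\Gamma_\delta=\Gamma\cap\delta^{-1}(\Lambda)\) has finite index in \(\Gamma\). Embed \(\Gamma_\delta\) into \(\Gamma\times\Lambda\) by \(\gamma\mapsto(\gamma,\delta(\gamma))\). For a finite dimensional unitary representation \(\sigma\) of \(\Gamma_\delta\), we call \(\Ind_{\Gamma_\delta}^{\Gamma\times\Lambda}\sigma\) an \emph{arithmetic correspondence}.
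\end{definition}

Our main result says that nothing else occurs. It is a counterpart of Margulis superrigidity in which the target group is replaced by its von Neumann algebra.

\begin{theorem}\label{thm:main}
Let \(n\ge3\), let \(\Gamma\le\PSL_n(\R)\) be a lattice, and let \(\Lambda\le\PGL_n(\R)\) be a discrete subgroup.
\begin{enumerate}[(i)]
\item\label{item:corr} Every weakly mixing right finite correspondence from \(\Gamma\) to \(\Lambda\) is a finite direct sum of arithmetic correspondences.
\item\label{item:index} Suppose \(L(\Gamma)\) embeds into \(pM_k(L(\Lambda))p\), where \(p\) has trace \(t>0\). Then \(\Lambda\) is a lattice, commensurable with \(\Gamma\) up to an automorphism of \(\PSL_n(\R)\). Moreover, \(t\) is an integer and the embedding has the finite Jones index
\[ t^2\,\covol(\Gamma)/\covol(\Lambda), \]
where both covolumes are taken in \(\PGL_n(\R)\).
\item\label{item:unital} Every embedding \(L(\Gamma)\to L(\Lambda)\) is given on the canonical unitaries by
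\[ u_\gamma\longmapsto\chi(\gamma)\,w\,v_{\delta(\gamma)}\,w^* \]
for an injective homomorphism \(\delta\colon\Gamma\to\Lambda\), a unitary character \(\chi\) of \(\Gamma\), and a unitary \(w\in L(\Lambda)\).
\end{enumerate}
\end{theorem}

The assumption \(n\ge3\) is needed, since a free lattice in \(\PSL_2(\R)\) already contains copies of itself of infinite index.

\begin{example}
Take \(\Lambda=\Gamma\), for instance \(\Gamma=\PSL_n(\Z)\). Then no proper subfactor of \(L(\Gamma)\) is isomorphic to \(L(\Gamma)\), and \(L(\Gamma)\) embeds into its amplification \(L(\Gamma)^t\) exactly if \(t\) is an integer.
\end{example}

\begin{example}
If \(\Lambda\le\PSL_n(\Z)\) has infinite index, then \(L(\PSL_n(\Z))\) embeds into no amplification of \(L(\Lambda)\). The same holds if \(\Lambda\) is a cocompact lattice.
\end{example}

We now describe the proof. Inducing the action of \(\Gamma\times\Lambda\) on \(B(\cH)\) yields a von Neumann algebra \(M\) with commuting actions of \(H=\SL_n(\R)\) and \(G=\PGL_n(\R)\). If \(M\) were abelian, it would encode a measurable cocycle for \(H\) with values in \(G\). Our key result, Theorem~\ref{thm:super}, extends cocycle superrigidity to this noncommutative setting: \(M\) contains an equivariant copy of \(L^\infty(G)\). This places a spectral measure on \(\cH\) for which a fundamental domain of \(\Lambda\) has finite rank. The measure is thus atomic, and Theorem~\ref{thm:main} follows.

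\smallskip
To find the copy of \(L^\infty(G)\), we push a noncommutative fundamental domain to infinity along a singular direction of \(H\). Since the centralizer of this direction is large, the limit is an operator valued measure on the projective space. A trace estimate shows that it is projection valued. We thus have one spectral measure for every point of \(\PP^{n-1}\), and the difficulty is to show that these measures commute with one another. We do this by induction on \(n\), passing to the pencil of lines through a point.

\smallskip
The induction ends with commuting actions of \(\SL_2(\R)\) and \(\PGL_2(\R)\). There is no rigidity in rank one in general, but we have gained that the second action is ergodic by itself. Its equivariant vectors can then be multiplied isometrically. Applied to the complementary series, this gives a second moment estimate, which in turn lifts the boundary measure to the space of horocycles. Since \(\PSL_2(\R)\) acts freely on pairs of horocycles with distinct centers, commutativity follows.

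\medskip
Our starting point was the work of Campagnolo and Kammeyer~\cite{CK}, who decide which products of free groups embed into a Lie group. They pass to Zariski closures and show that commuting free subgroups need separate room in the root system. No Zariski closure is available inside \(L(\Lambda)\), and Proposition~\ref{prop:rank} is our substitute for this principle.

The problem of recovering a lattice from its von Neumann algebra goes back to Connes~\cite{Connes}. OpenAI~\cite{OpenAI1,OpenAI2} recently announced a solution for property~(T) lattices over local fields of characteristic zero, along with a description of their finite index correspondences. That work is the counterpart of Mostow rigidity and covers many more groups than ours. We therefore claim no novelty for the case of Theorem~\ref{thm:main} in which the index is assumed finite. What is new is that finiteness of the index and of the covolume of \(\Lambda\) are conclusions. Our proof does not use~\cite{OpenAI1,OpenAI2}. Embeddings of arbitrary index were classified for certain specially constructed factors by Popa and Vaes~\cite{PV}. Ioana, Popa, and Vaes~\cite[Section~3]{IPV} give a criterion for an isomorphism to have the form in part~\eqref{item:unital} and leave its analogue for embeddings open.

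Several ideas below are borrowed. The overall scheme follows Zimmer~\cite{Zimmer} and Furman~\cite{Furman}, and our systems are one-sided versions of the couplings of Ishan, Peterson, and Ruth~\cite{IPR}. Partial flag varieties were brought to bear on \(L(\Gamma)\) by Boutonnet, Ioana, and Peterson~\cite{BIP}. The use of exactness in Section~\ref{sec:S3} is due to Ozawa~\cite{Ozawa}. Multiplying equivariant vectors is a standard device for ergodic actions of compact groups~\cite{HLS}.

\medskip
Section~\ref{sec:systems} introduces noncommutative cocycles. Section~\ref{sec:boundary} studies their boundary limits and proves the rank inequality. Section~\ref{sec:super} contains the superrigidity theorem, from which Theorem~\ref{thm:main} is deduced in Section~\ref{sec:lattices}.

\section{Noncommutative cocycles}\label{sec:systems}

All von Neumann algebras have separable predual, all actions are continuous, and limits of operators are \(\sigma\)-weak unless stated otherwise. We write \(H=H_m=\SL_m(\R)\) for \(m\ge2\). A \emph{root \(\SL_2\)} is a conjugate of the upper left \(\SL_2(\R)\) in \(H\). The letter \(G\) denotes a finite product of groups \(\PGL_k(\R)\), with identity component \(G^0\), maximal compact subgroup \(K\), and minimal parabolic subgroup \(P\).

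A \emph{measure} on a locally compact space \(X\) with values in a von Neumann algebra is a positive linear map on \(C_0(X)\), extended to bounded Borel functions. It is \emph{normalized} if it has mass \(1\), and \emph{sharp} if it is projection valued. We will often use the following observation.
\begin{equation}\label{eq:sharp}
\parbox{0.85\textwidth}{If normalized measures satisfy \(\varphi(f)\psi(f')=0\) for all \(f,f'\in C_c(X)\) with disjoint supports, then they are equal and sharp.}
\end{equation}
Indeed, regularity gives \(\varphi(B)\psi(B^c)=0\) for all Borel sets \(B\), whence \(\varphi(B)=\varphi(B)\psi(B)=\psi(B)\). Also, if a normalized measure has a sharp image under a map \(X\to X'\), then it commutes with this image and is linear over the functions on \(X'\), by the multiplicative domain argument.

\begin{definition}
An \emph{\((H,G)\)-system} is a nonzero von Neumann algebra \(M\) with commuting actions \(\alpha\) of \(H\) and \(\beta\) of \(G\) such that:
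\begin{enumerate}[(S1)]
\item there is \(d\in M_+\), called a \emph{position}, with \(\int_G\beta_s(d)\,ds=1\);
\item the fixed point algebra \(M^G\) has a faithful normal \(\alpha\)-invariant state \(\tau\);
\item if \(J\) is a root \(\SL_2\), there is no nonzero \(G\)-equivariant measure on \(G/P\) with values in \(M^J\).
\end{enumerate}
The system is \emph{ergodic} if \(M^{H\times G}=\C\) and \emph{homogeneous} if \(M^G=\C\). It has \emph{degree} \(m\) if \(H=H_m\) and \(G=\PGL_m(\R)\). A \emph{symmetry} is an automorphism of \(M\) which commutes with \(\beta\) and preserves \(\tau\).
\end{definition}

\begin{example}
A cocycle \(H\times X\to G\) over a probability measure preserving action defines commuting actions on \(L^\infty(X\times G)\) satisfying (S1) and (S2). Condition (S3) rules out \(J\)-equivariant fields of measures on \(G/P\). If \(X\) is a point, the cocycle is a homomorphism and \(L^\infty(G)\) has only scalar \(G\)-fixed points.
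\end{example}

We write \(E(x)=\int_G\beta_s(x)\,ds\) for the operator valued weight from \(M\) to \(M^G\). A position \(d\) defines the normalized equivariant measure
\[ \iota(f)=\int_Gf(s)\beta_s(d)\,ds \]
on \(G\). Conversely, evaluating a normalized equivariant measure on \(G\) or \(G/K\) at a positive \(C_c\)-function of integral one gives a position. The Poisson transform \(\mathsf Pf(s)=\int_Kf(skP)\,dk\) turns equivariant measures on \(G\) into equivariant measures on \(G/P\). So by (S3), no position is \(H\)-invariant, and \(G\) is nontrivial.

Different positions need not commute. They are nevertheless at bounded distance in the following uniform sense.

\begin{lemma}\label{lem:distance}
Let \(\iota,\iota'\) come from positions \(d,d'\), let \(\omega\) be a normal state, and let \(\varepsilon>0\). There is a finite set \(C\subset G\) such that
\[ \omega(\theta\iota'(B))^{1/2}\le\omega(\theta\iota(BC))^{1/2}+\varepsilon \]
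for all symmetries \(\theta\) and all Borel sets \(B\subset G\).
\end{lemma}

\begin{proof}
The function \(s\mapsto\beta_s(d^{1/2})\) defines an isometry \(V\in B(\C,L^2(G))\bar\otimes M\) with \(\iota(f)=V^*fV\). Define \(V'\) likewise. The contraction \(X=V'V^*\) is fixed by the diagonal action of \(G\) on \(B(L^2(G))\bar\otimes M\), where \(G\) acts on \(L^2(G)\) by left translations. By the commutation theorem for crossed products~\cite[Section~X.1]{Takesaki}, the fixed point algebra is generated by the right translations and the functions \(s\mapsto\beta_s(x)\) for \(x\in M\).

Kaplansky's theorem gives a contraction \(X_0\) in the \(*\)-algebra they generate such that \(y=V^*(X-X_0)^*(X-X_0)V\in M^G\) has \(\tau(y)\) as small as we please. Since \(\|y\|\le4\) and \(\tau\) is faithful and \(\theta\)-invariant, we can arrange \(\omega(\theta(y))\le\varepsilon^2\) for all \(\theta\). There is a finite set \(C\) with \(1_BX_0=1_BX_01_{BC}\) for all \(B\). Now apply the triangle inequality to
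\[ 1_BV'=1_BX_01_{BC}V+1_B(X-X_0)V. \qedhere \]
\end{proof}

\section{Boundary limits and the rank inequality}\label{sec:boundary}

Let \(\overline Y\) be the maximal Satake compactification of \(Y=G/K\), see~\cite{GJT}. For \(\PGL_k(\R)\), its points are the flags in \(\R^k\) together with a Euclidean norm up to scale on each subquotient. It has one stratum \(Z_Q\) for each standard parabolic subgroup \(Q\), with \(Z_G=Y\). Let \(G_Q\) be the product of the projective linear groups of the diagonal blocks of \(Q\), and let \(R_Q\) be the kernel of \(Q\to G_Q\). Then \(Z_Q\) fibers over \(G/Q\), and the fiber is the symmetric space of \(G_Q\). If \(s_jK\to z\in Z_Q\) and \((c_j)\) is bounded, all limit points of \(s_jc_jK\) lie in the fiber of \(z\).

Let \((\theta_j)\) be a sequence of symmetries. Along a subsequence, the measures \(\theta_j\iota\) converge on \(C(\overline Y)\) to a normalized equivariant measure \(\varphi\). We denote by \(\pi_Q\) the image on \(G/Q\) of the restriction of \(\varphi\) to \(Z_Q\).

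\begin{lemma}\label{lem:flags}
The measures \(\pi_Q\) do not depend on the position. In particular, they are fixed by every symmetry which commutes with all \(\theta_j\).
\end{lemma}

\begin{proof}
Let \(\varphi'\) be a limit of \(\theta_j\iota'\), and let \(B\subset Z_Q\) be compact. Apply Lemma~\ref{lem:distance} to shrinking open neighborhoods of \(B\). By the property of \(\overline Y\) just recalled, we get \(\omega(\varphi'(B))\le\omega(\varphi(B_1))\), where \(B_1\) is the union of the fibers meeting \(B\). Hence \(\pi_Q'\le\pi_Q\), and equality holds by symmetry. For the last assertion, take \(d'=\theta(d)\).
\end{proof}

\begin{lemma}\label{lem:residue}
If a diagonal block \(H_k\le H\) with \(k\ge2\) fixes \(\pi_Q\neq0\), then there is an \((H_k,G_Q)\)-system.
\end{lemma}

\begin{proof}
Represent \(M\) in standard form, and let \(\pi_Q(f)=W^*\hat\pi(f)W\) be the minimal Stinespring dilation. The commutant \(M'\) and the canonical unitary representation of \(H_k\times G\) lift to the dilation space. Let \(D\) be the commutant of \(\hat\pi\) and of the lifted \(M'\). Then \(x\mapsto W^*xW\) is a faithful, normal, equivariant, positive map \(D\to M\). As \(\hat\pi\) is central in \(D\), imprimitivity~\cite[Section~X.4]{Takesaki} gives \(D=\Ind_Q^GD_0\), and \(H_k\) acts on \(D_0\) commuting with \(Q\).

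We claim that \(D_0^{R_Q}\) is the required system. Its \(G_Q\)-fixed point algebra is \(D^G\), so a multiple of \(\tau(W^*\cdot W)\) verifies (S2). A measure violating (S3) would induce a measure on \(G/P\) with values in \(D^J\), and thus one with values in \(M^J\).

For \(F\in C_c(Z_Q)_+\), the map \(f\mapsto\varphi(fF)\) on \(C(G/Q)\) is dominated by a multiple of \(\pi_Q\). By Arveson's Radon--Nikodym theorem, it equals \(W^*\hat\pi(f)\hat\varphi(F)W\) for a unique \(\hat\varphi(F)\in D\). This defines a normalized, equivariant, \(C(G/Q)\)-linear measure \(\hat\varphi\). By equivariance, its values on \(C_c(Z_Q)\) are norm continuous functions \(G\to D_0\). Evaluating at the identity gives a normalized \(Q\)-equivariant measure on the symmetric space of \(G_Q\). Its values are fixed by \(R_Q\), which proves (S1).
\end{proof}

We call \(D_0^{R_Q}\) the \emph{residue} of \(D\).

\begin{lemma}\label{lem:drop}
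Let \(G=G_1\times G_2\). Suppose that \(\alpha_h\iota(f\otimes1)\) does not tend to zero as \(h\to\infty\) in \(H\), for some \(f\in C_c(G_1)_+\). Then there is an \((H,G_2)\)-system.
\end{lemma}

\begin{proof}
The weight \(\tau\circ\int_{G_1}\beta_s\,ds\) on \(M^{G_2}\) is \(H\)-invariant and finite on \(\iota(f\otimes1)\). Let \(d_0\ne0\) be a limit point of \(\alpha_h\iota(f\otimes1)\). The GNS map of the weight is weakly closed, so the Howe--Moore theorem shows that \(d_0\) is \(H\)-invariant. The operator \(\int_{G_1}\beta_s(d_0)\,ds\) is bounded, and its support \(e\) is fixed by \(H\times G\).

The algebra \(eM^{G_1}e\) inherits (S1) and (S2). Write \(P=P_1\times P_2\). If a measure \(\psi\) on \(G_2/P_2\) violated (S3) for this algebra, then
\[ f_1\otimes f_2\longmapsto\int_{G_1}\mathsf Pf_1(s)\,\beta_s(d_0^{1/2})\,\psi(f_2)\,\beta_s(d_0^{1/2})\,ds \]
would violate (S3) for \(M\). It is nonzero because \(\psi(1)\) is \(G_1\)-invariant and supported under \(e\).
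\end{proof}

\begin{proposition}\label{prop:rank}
If an \((H_m,G)\)-system exists, then \(G\) has a factor \(\PGL_k(\R)\) with \(k\ge m\).
\end{proposition}

\begin{proof}
For \(m=2\), this says that \(G\) is nontrivial. Take a counterexample with \(m\) minimal, and then with \(\dim G\) minimal. Put
\[ a(t)=\operatorname{diag}(e^{(m-1)t},e^{-t},\dots,e^{-t})\in H_m \]
and form a limit \(\varphi\) along \(\alpha_{a(t_j)}\) with \(t_j\to\infty\). Choose \(Q\) with \(\pi_Q\ne0\). By Lemma~\ref{lem:drop} and minimality, \(Q\) is proper in every nontrivial factor of \(G\). So all blocks of \(G_Q\) have size at most \(m-2\). The lower right block \(H_{m-1}\) centralizes \(a(t)\), and Lemmas~\ref{lem:flags} and~\ref{lem:residue} give an \((H_{m-1},G_Q)\)-system. This contradicts the choice of \(m\).
\end{proof}

The faithful normal semifinite weight \(\Tr=\tau\circ E\) is invariant under \(H\times G\). We call the system \emph{tracial} if \(\Tr\) is a trace.

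\begin{corollary}\label{cor:degree}
Let \(M\) be a system of degree \(m\).
\begin{enumerate}[(i)]
\item\label{item:escape} For \(f\in C_c(G)\), we have \(\alpha_h\iota(f)\to0\) as \(h\to\infty\).
\item\label{item:tight} If the symmetries \(\theta_j\) commute with \(H\), then \(\varphi\) is carried by \(Y\).
\item\label{item:tracial} Some invariant unital subalgebra of \(M\) is a tracial system.
\end{enumerate}
\end{corollary}

\begin{proof}
Part~\eqref{item:escape} is Lemma~\ref{lem:drop} with \(G_2\) trivial. Part~\eqref{item:tight} follows from Lemmas~\ref{lem:flags} and~\ref{lem:residue} and Proposition~\ref{prop:rank}. The modular automorphisms of \(\Tr\) are symmetries commuting with \(H\). By~\eqref{item:tight}, they carry \(\iota\) to a family of measures which is tight in every normal state. So any limit point of the Ces\`aro averages of \(d\) under the modular group is a position. The centralizer of \(\Tr\) is then the desired subalgebra.
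\end{proof}

For positive \(x,y\) in a tracial system, \(\Tr(xy)\) stands for \(\Tr(y^{1/2}xy^{1/2})\). This is lower semicontinuous in each variable.

\begin{lemma}\label{lem:tools}
Let \(M\) be an ergodic tracial system, and let \(U\le H\) be closed and noncompact.
\begin{enumerate}[(i)]
\item\label{item:moore} We have \(M^{U\times G}=\C\). If \(x,y\in M^U_+\) and \(\Tr(xy)<\infty\), then \(xy=0\).
\item\label{item:mautner} If \(h_j^{-1}uh_j\to1\) and the functions \(f_j\) are uniformly bounded, then \(u\) fixes every limit point of \(\alpha_{h_j}\iota(f_j)\).
\item\label{item:pair} Let \(\psi\) be a normalized equivariant measure on a \(G\)-space \(X\). For \(h\in H\) and finitely many positive bounded functions \(f_i,f_i'\), we have
\[ \sum_i\Tr\big(\alpha_h\iota(f_i)\,\psi(f_i')\big)\le\sup_{z\in X}\int_G\sum_if_i(s)f_i'(sz)\,ds. \]
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{item:moore} The first assertion is Howe--Moore for \(L^2(M^G)\). Howe--Moore for \(L^2(M)\) shows that \(z=y^{1/2}xy^{1/2}\) is \(H\)-invariant, so \(E(z)\) is a scalar. If \(z\neq0\), a multiple of \(z\) is an \(H\)-invariant position, which is impossible.

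\eqref{item:mautner} Put \(u_j=h_j^{-1}uh_j\). If \(q\ge0\) and \(E(q)\) is bounded, then
\[ \big|\Tr\big(q\,(\alpha_u-\mathrm{id})\alpha_{h_j}\iota(f_j)\big)\big|\le\|f_j\|_\infty\,\|E(q)\|\,\|\alpha_{u_j}(d)-d\|_1\longrightarrow0. \]
Such \(q\) span a dense subspace of \(L^1(M)\), since they include \(\iota(C)x\iota(C)\) for \(x\in M_+\) and compact \(C\).

\eqref{item:pair} As \(\Tr(d)=1\), the formula \(\nu(f')=\Tr(\alpha_h(d)\psi(f'))\) defines a probability measure on \(X\). By invariance of the trace, the left hand side equals \(\int_X\int_G\sum_if_i(s)f_i'(sz)\,ds\,d\nu(z)\).
\end{proof}

\section{Superrigidity of noncommutative cocycles}\label{sec:super}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:super}
Let \(M\) be an ergodic system of degree \(m\ge3\) or a homogeneous system of degree two. Then there are a nontrivial continuous homomorphism \(\vartheta\colon H\to G\) and an embedding \(\Theta\colon L^\infty(G)\to M\) such that
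\[ \alpha_h\beta_s\Theta(f)=\Theta\big(f(s^{-1}\,\cdot\,\vartheta(h))\big). \]
If \(M\) is homogeneous, then \(\Theta\) is onto.
\end{theorem}

We start with surjectivity, which is a case of Landstad duality. Suppose a homogeneous system contains \(L^\infty(G)\) as a \(G\)-equivariant unital subalgebra. For \(x\in M\) and \(f_0,f_1,f_2\in C_c(G)\), the operator \(E(f_1xf_2)\) is a scalar. Therefore \(\int f_0\,\beta_s(f_1)\,\beta_s(xf_2)\,ds\) lies in \(L^\infty(G)\). The functions \((s,t)\mapsto f_0(t)f_1(s^{-1}t)\) span a dense subspace of \(C_c(G\times G)\). Concentrating \(s\) at the identity, we get \(f_0xf_2\in L^\infty(G)\), so \(M=L^\infty(G)\). The commuting action of \(H\) is then by right translations, and it is nontrivial by (S3).

For existence, we argue by induction on \(m\). By Corollary~\ref{cor:degree}\,\eqref{item:tracial}, we may assume that \(M\) is tracial.

\subsection{Homogeneous systems of degree two}

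By the above, it suffices to find a \(G\)-equivariant copy of \(L^\infty(G)\). The algebra \(M^{G^0}\) has dimension at most two, so \(H\) fixes it pointwise. Passing to its relative commutant, we may assume that it is central. We choose \(d\) invariant under \(\SO(2)\le H\), and we represent the elements of \(G\) by matrices of determinant \(\pm1\). Homogeneity gives
\begin{equation}\label{eq:schur}
\int_G\beta_s(xy)\,ds=\Tr(xy)\,1\qquad\text{for }x,y\in M\cap L^2(M).
\end{equation}

\subsubsection{Concentration of lengths}

Consider the probability measures \(\mu_h(f)=\Tr(d\,\alpha_h\iota(f))\) on \(G\).

\begin{lemma}\label{lem:concentration}
There are \(c,C>0\) and numbers \(r(t)\to\infty\) such that for large \(t\),
\[ \mu_{a(t)}\{s\in G\colon r(t)\le\|s\|\le Cr(t)\}\ge c. \]
\end{lemma}

\begin{proof}
For a unitary representation \(\sigma\) of \(G\) on \(\cH_\sigma\), let
\[ \cV(\sigma)=\{v\in B(\C,\cH_\sigma)\bar\otimes M\colon\beta_s(v)=\sigma(s)^{-1}v\text{ for all }s\in G\}. \]
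The scalars \(v^*v'\) make \(\cV(\sigma)\) a Hilbert space whose norm is the operator norm, and \(H\) acts on it unitarily. Viewing \(v\) as a column \((v_i)\), we put \(v\cdot v=(v_iv_j)\in\cV(\sigma\otimes\sigma)\). The matrix coefficient of \(v\cdot v\) under \(H\) is the square of that of \(v\).

For a unit vector \(o\in\cH_\sigma\), let \(\xi=\int\sigma(s)o\otimes\beta_s(d)\,ds\in\cV(\sigma)\). This is a contraction: it is the compression, by the isometry \(V\) from Lemma~\ref{lem:distance}, of the isometry given by \(s\mapsto\sigma(s)o\). Pairing the scalar \(\xi^*v=\int\beta_s(d\,o^*v)\,ds\) with \(d\) gives
\begin{equation}\label{eq:xi}
\xi^*v=\Tr(d\,o^*v),\qquad\xi^*\alpha_h(\xi)=\int\langle\sigma(s)o,o\rangle\,d\mu_h(s).
\end{equation}

For \(0<\varepsilon<\frac12\), let \(\sigma_\varepsilon\) be the complementary series representation with spherical function \(\phi_\varepsilon(s)\asymp\|s\|^{-2\varepsilon}\), and put \(\phi_0=1\). It acts on \(\ell^2(\Z)\), with raising operator
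\[ e_l\mapsto\sqrt{l(l+1)+\varepsilon(1-\varepsilon)}\;e_{l+1}. \]
The generators differ from those at \(\varepsilon=0\) by operators of norm \(O(\sqrt\varepsilon)\). Hence \(\sigma_\varepsilon\) converges in norm, locally uniformly, to the sum \(\sigma_0\) of the trivial representation on \(\C e_0\) and a discrete series representation.

From now on, \((\sigma,o)\) is either \((\sigma_\varepsilon,e_0)\) or its tensor square. In both cases, the limit representation on \(o^\perp\) lies in a multiple of the regular representation. So it admits a normalized equivariant measure \(T\) on \(G/P\) with values in \(B(o^\perp)\).

Fix \(0<\eta_0<\frac12\) and decompose the \(\SO(2)\)-fixed vectors of \(\cV(\sigma)\) over the spherical dual of \(H\). Call the spectral subspace belonging to the functions \(\phi_\eta\) with \(0\le\eta<\eta_0\) the \emph{low subspace}. An \(\SO(2)\)-fixed unit vector orthogonal to it has a matrix coefficient bounded by \(\phi_{\eta_0}\).

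\smallskip
\emph{Claim. For some \(\eta_0\), the low subspace has dimension at most one for all small \(\varepsilon\).}

Otherwise there are \(\varepsilon_j\to0\) and asymptotically \(H\)-invariant unit vectors \(v_j\) orthogonal to the corresponding \(\xi\). The contractions \(x_j=o^*v_j\) satisfy \(\|\beta_s(x_j)-x_j\|\to0\) locally uniformly, and \(\Tr(dx_j)=0\) by~\eqref{eq:xi}. By homogeneity, \(x_j\to0\), and along a subsequence \(x_j^*x_j\) tends to a scalar \(c_0\).

By~\eqref{eq:schur}, the map \(z\otimes y\mapsto(s\mapsto z\beta_s(y))\) is an isometry from \(L^2(M)\otimes L^2(M)\) to \(L^2(G,L^2(M))\). We apply it to the weakly null sequence \(dx_j^*\otimes x_jd^{1/2}\). For \(f\in C_c(G)\), this gives
\[ 0=\lim_j\int f(s)\Tr\big(dx_j^*\beta_s(x_jd^{1/2})d^{1/2}\big)\,ds=c_0\int f(s)\Tr\big(d\beta_s(d^{1/2})d^{1/2}\big)\,ds. \]
Taking \(f\ge0\) supported near the identity, we find \(c_0=0\). So \(w_j=(1-oo^*)v_j\) satisfies \(w_j^*w_j\to1\). A limit point of the maps \(f\mapsto w_j^*T(f)w_j\) is then a normalized equivariant measure on \(G/P\) with values in \(M^H\). This contradicts (S3) and proves the claim.

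\smallskip
As \(\varepsilon\to0\), the vector \(\xi\in\cV(\sigma_\varepsilon)\) is asymptotically invariant with norm tending to one, by~\eqref{eq:xi}. So the low subspace of \(\cV(\sigma_\varepsilon)\) is spanned by a unit vector \(v\) not orthogonal to \(\xi\), and its coefficient is \(\phi_\eta\) with \(\eta\to0\). Then \(v\cdot v\) is asymptotically invariant, too. It thus has a nonzero component in the low subspace of \(\cV(\sigma_\varepsilon\otimes\sigma_\varepsilon)\), whose coefficient we call \(\phi_{\eta'}\).

Fix such an \(\varepsilon\) with \(2\eta<\eta_0\). The coefficient of \(v\cdot v\) satisfies \(\phi_\eta^2\ge c'\phi_{\eta'}-\phi_{\eta_0}\) with \(c'>0\), whence \(\phi_{\eta'}\lesssim\phi_\eta^2\). For large \(t\), formula~\eqref{eq:xi} in the two cases now yields
\[ \int\phi_\varepsilon^2\,d\mu_{a(t)}\lesssim\phi_\eta(a(t))^2\lesssim\Big(\int\phi_\varepsilon\,d\mu_{a(t)}\Big)^2. \]
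By the inequalities of Paley--Zygmund and Markov, \(\phi_\varepsilon\) is comparable to its mean on a set of measure at least \(c\). The mean tends to zero by Corollary~\ref{cor:degree}\,\eqref{item:escape}.
\end{proof}

\subsubsection{A sharp measure on the space of horocycles}

Let \(\Xi=(\R^2\setminus0)/\pm1\), and let \(U\le H\) be the upper unipotent subgroup. We call subsets of \(\Xi\) or \(\PP^1\) \emph{transversal} if their images in \(\PP^1\) are disjoint.

Choose \(t_j\to\infty\) such that \(\alpha_{a(t_j)}\iota\) converges on \(\overline Y\). By Corollary~\ref{cor:degree}\,\eqref{item:escape}, the limit is a normalized measure \(\pi\) on \(\PP^1\). We may assume that the images of \(\alpha_{a(t_j)}\iota\) under \(s\mapsto\pm s/r(t_j)\) also converge, on compactly supported functions of nonzero matrices. This limit lives on the matrices of rank one and is nonzero by Lemma~\ref{lem:concentration}. Push it to \(\Xi\) by \(\pm zy^{\mathsf T}\mapsto\pm z\), where \(|y|=1\), and divide by its scalar mass. We get a normalized equivariant measure \(\Pi_0\) on \(\Xi\). By Lemma~\ref{lem:tools}\,\eqref{item:mautner}, both \(\pi\) and \(\Pi_0\) are fixed by \(U\).

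Let \(F\in C_c(\Xi)_+\) and \(f\in C(\PP^1)_+\) have transversal supports. We claim that
\begin{equation}\label{eq:finite}
\Tr\big(\Pi_0(F)\,\alpha_h\pi(f)\big)<\infty\qquad\text{for all }h\in H.
\end{equation}
Indeed, the elements \(s=k\operatorname{diag}(\rho,\rho^{-1})k'\) with \(\rho\asymp r\) have Haar measure \(O(r^2)\). If \(s\) maps a given line \(\ell\) to a line at a definite angle from \(ke_1\), then \(k'\ell\) lies within \(O(r^{-2})\) of \(e_2\). So these \(s\) have bounded measure, uniformly in \(r\) and \(\ell\). Lemma~\ref{lem:tools}\,\eqref{item:pair} and lower semicontinuity give~\eqref{eq:finite}.

For \(h=1\), Lemma~\ref{lem:tools}\,\eqref{item:moore} shows \(\Pi_0(F)\pi(f)=0\). By~\eqref{eq:sharp}, the measure \(\pi\) is sharp and is the image of \(\Pi_0\).

For \(\chi\in\R\), the operator \(y_\chi=\Pi_0(|z|^{i\chi})\) commutes with \(\pi\) and satisfies
\[ \beta_s(y_\chi)=\pi(c_s^{i\chi})\,y_\chi,\qquad\text{where }c_s([z])=|s^{-1}z|/|z|. \]
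By homogeneity, any operator with these two properties is a multiple of a unitary, which is determined by \(\chi\) up to a scalar. Since \(y_\chi\) is strongly continuous and \(y_0=1\), these unitaries exist for all \(\chi\) and form a continuous projective representation of \(\R\). It lifts to a one-parameter group \((u_\chi)\). The joint spectral measure of \(\pi\) and \((u_\chi)\) is a sharp normalized equivariant measure \(\Pi\) on \(\Xi\).

The scalar function \(y_\chi u_\chi^*\) is continuous and positive definite. So \(\Pi_0\) is the convolution of \(\Pi\) with a probability measure in the radial direction. Hence \(\Pi(F)\le\Pi_0(F_1)\) for some \(F_1\in C_c(\Xi)\) with the same directions as \(F\), and~\eqref{eq:finite} holds for \(\Pi\) as well.

\subsubsection{Commutation}

Fix \(h\in H\) and put \(\pi'=\alpha_h\pi\). The formula
\[ \Delta(F_1\otimes f\otimes F_2)=\Pi(F_1)\pi'(f)\Pi(F_2) \]
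defines an operator valued distribution on \(\Xi\times\PP^1\times\Xi\). We claim that it vanishes on the open set \(O\) of pairwise transversal triples.

Let \(\Psi=F_1\otimes f\otimes F_2\in C_c^\infty(O)\). By~\eqref{eq:finite}, the operator \(\Delta(\Psi)\) is a product of two elements of \(M\cap L^2(M)\). Its trace vanishes because \(F_1F_2=0\), and this remains so after multiplication by a central projection. Since \(M^{G^0}\) is central, \eqref{eq:schur} gives \(\int_{G^0}\beta_s(\Delta(\Psi))\,ds=0\). Now multiply from the left and right by \(\Pi(F_3)\) and \(\Pi(F_4)\), where \(F_3,F_4\in C_c^\infty(\Xi)\) have transversal supports. As \(\Pi\) is sharp, we see that \(\Delta\) annihilates
\[ (F_3\otimes1\otimes F_4)\cdot\int_{G^0}\Psi(s^{-1}\,\cdot\,)\,ds. \]
The group \(G^0=\PSL_2(\R)\) acts freely and properly on transversal pairs in \(\Xi\). In fact \(O\cong G^0\times(G^0\backslash O)\), where the first coordinate depends only on the two outer entries. So the displayed functions span a dense subspace of \(C_c^\infty(O)\), and the claim follows.

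By (S3), we can choose \(h\) with \(\pi'\ne\pi\). By~\eqref{eq:sharp}, there are positive test functions \(F,f\) with transversal supports such that \(y=\Pi(F)\pi'(f)\Pi(F)\ne0\). This operator has finite trace, and by the claim it commutes with \(\pi\). So \(y/\Tr(y)\) is a position whose measure \(\iota'\) commutes with \(\pi\).

By Lemma~\ref{lem:flags}, the diagonal matrices of \(H\) fix \(\pi\). Hence \(\alpha_{a(-t_j)}\iota'\) also commutes with \(\pi\). Let \(w\) be the rotation by a right angle, so that \(a(-t)=wa(t)w^{-1}\). By Lemma~\ref{lem:flags} again, \(\alpha_{a(-t_j)}\iota'\) converges to \(\alpha_w\pi\). Thus \(\pi\) commutes with \(\alpha_w\pi\).

The translates of \(\pi\) are indexed by \(\PP^1\), on which \(H\) is doubly transitive. So they all commute, and we can view them as \(\PP^1\)-valued functions on one measure space. The set where two of them agree is \(G\)-invariant. It is not conull, since \(\pi\) is not \(H\)-invariant, so it is null. Three translates therefore define an equivariant map to the triples of distinct points in \(\PP^1\), which form a copy of \(G\). This settles degree two.

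\subsection{The inductive step}

Now let \(M\) be ergodic and tracial of degree \(m\ge3\). Let \(H_x\) be the stabilizer in \(H\) of \(x=[e_1]\in\PP^{m-1}\), let \(N\) be its unipotent radical, and let \(H_{m-1}\) be the lower right block.

\subsubsection{A sharp measure on projective space}

Form a limit along \(\alpha_{a(t_j)}\) with \(t_j\to\infty\). By Corollary~\ref{cor:degree}\,\eqref{item:escape}, Lemmas~\ref{lem:flags} and~\ref{lem:residue}, and Proposition~\ref{prop:rank}, it is carried by the two strata over the points and over the hyperplanes. Composing \(\beta\) with the inverse transpose if necessary, we may assume that the stratum \(Z\) over the points has nonzero mass. The limit is fixed by \(N\) by Lemma~\ref{lem:tools}\,\eqref{item:mautner}, so this mass is a scalar. Let \(\varphi\) be the normalized restriction to \(Z\), and let \(\pi\) be its image on \(\PP^{m-1}\). By Lemma~\ref{lem:flags}, all of \(H_x\) fixes \(\pi\).

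Via \(sK\mapsto|s^{-1}\cdot|^2\), the open subset \(Y\cup Z\) of \(\overline Y\) consists of the positive semidefinite quadratic forms of corank at most one, up to scale. The map \(Z\to\PP^{m-1}\) takes the kernel. Let \(O\subset(Y\cup Z)\times Z\) be the open set of pairs whose kernels meet trivially. For such a pair, write \(\det(q+\lambda q')=\sum c_i\lambda^i\). Simultaneous diagonalization shows \(c_1,c_2>0\), where we use \(m\ge3\). Hence
\[ ([q],[q'])\longmapsto[q+(c_1/c_2)\,q'] \]
is a continuous equivariant map \(O\to Y\), so \(G\) acts properly on \(O\). Choose a continuous function \(\chi\ge0\) on \(O\) with \(\int_G\chi(s\,\cdot\,)\,ds=1\).

Let \(\psi\) be a normalized equivariant measure on \(Z\). We extend functions from \(Z\) to small neighborhoods in \(Y\cup Z\), apply Lemma~\ref{lem:tools}\,\eqref{item:pair}, and pass to the limit. This shows that \(\Tr(\varphi(F)\psi(F'))\) is finite for \(F\otimes F'\in C_c(O\cap Z^2)_+\). It also shows that finite sums of such terms are uniformly bounded when \(\sum F_i\otimes F_i'\le\chi\). Thus:
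\begin{equation}\label{eq:radon}
\parbox{0.85\textwidth}{The traces \(\Tr(\varphi(F)\psi(F'))\) define an invariant Radon measure on \(O\cap Z^2\), and \(\chi\) is integrable for it.}
\end{equation}
Taking \(\psi=\varphi\), we conclude from Lemma~\ref{lem:tools}\,\eqref{item:moore} and~\eqref{eq:sharp} that \(\pi\) is sharp.

No dilation is therefore needed in Lemma~\ref{lem:residue}. Let \(D\) be the commutant of \(\pi\) in \(M^N\). It contains the range of \(\varphi\), and \(D^G=\C\). Its residue is thus a homogeneous system of degree \(m-1\), on which \(H_x\) acts. By induction, the residue is \(L^\infty(\PGL_{m-1}(\R))\).

Let \(X\) be the space of linear surjections \(A\colon\R^m\to\R^{m-1}\) up to scale. Inducing the residue back to \(G\), we obtain a sharp normalized equivariant measure \(\Phi\) on \(X\) whose image under \(A\mapsto\ker A\) is \(\pi\). The group \(H_x\) acts on it through \(A\mapsto\varrho(h)A\), where \(\varrho\colon H_x\to\PGL_{m-1}(\R)\) is trivial on \(N\) and nontrivial on \(H_{m-1}\). The range of \(\varphi\) lies in that of \(\Phi\). So by equivariance,
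\begin{equation}\label{eq:kappa}
\varphi(F)=\Phi\Big(A\mapsto\int F(q\circ A)\,d\kappa(q)\Big)
\end{equation}
for a probability measure \(\kappa\) on the positive definite forms on \(\R^{m-1}\).

\subsubsection{Comparing two pencils}

Let \(w\in H\) be the rotation by a right angle in the \((e_1,e_2)\)-plane, and put \(x'=wx\) and \(\Phi'=\alpha_w\Phi\). By~\eqref{eq:radon} and~\eqref{eq:kappa}, the formula
\[ \mu(F\otimes F')=\Tr(\Phi(F)\Phi'(F')) \]
defines a \(G\)-invariant Radon measure on the pairs \((A,A')\) with distinct kernels, and its quotient by \(G\) is a finite measure. If \(\mu\) were zero, then \(\alpha_w\pi=\pi\) by~\eqref{eq:sharp}. Then \(H\) would fix \(\pi\), against Lemma~\ref{lem:residue} and Proposition~\ref{prop:rank}. So \(\mu\ne0\).

The group
\[ S=\begin{pmatrix}I_2&*\\0&\SL_{m-2}(\R)\end{pmatrix} \]
fixes \(x\) and \(x'\), is normalized by \(w\), and preserves \(\mu\). Therefore the \(G\)-invariant functions \(A(\ker A')\) and \(A'(\ker A)\) have finite \(\varrho(S)\)-invariant distributions on \(\PP^{m-2}\). As \(S\) is generated by unipotent one-parameter groups, Poincar\'e recurrence shows that both distributions are carried by fixed points of \(\varrho(S)\).

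Up to conjugacy, the restriction of \(\varrho\) to \(H_{m-1}\) is the standard representation or its dual. For \(m=3\), the two are conjugate. For \(m\ge4\), the group \(S\) has no fixed point in the dual one. Hence we may identify \(\R^{m-1}\) with \(\R^m/x\) so that \(\varrho\) is the standard action of \(H_{m-1}N\). It is then standard on all of \(H_x\), because the image of this normal subgroup has trivial centralizer. The only fixed point of \(S\) is the image \(b\) of \(x'\). Consequently,
\begin{equation}\label{eq:link}
A^{-1}(b)=\ker A+\ker A'=A'^{-1}(b)\qquad\text{for \(\mu\)-almost all }(A,A').
\end{equation}

\subsubsection{Commutation}

Let \(\lambda\) and \(\lambda'\) be the images of \(\Phi\) and \(\Phi'\) under \(A\mapsto A^{-1}(b)\). They are sharp measures on the Grassmannian of planes, and \(\lambda\) is fixed by the upper triangular group \(B\le H\). Choose a nonzero square integrable operator \(T=\Phi(F)\Phi'(F')\), where \(F\otimes F'\) is supported on pairs with distinct kernels. By~\eqref{eq:link},
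\[ \|\lambda(f)T-T\lambda'(f)\|_2^2=\int|f(A^{-1}b)-f(A'^{-1}b)|^2\,|F(A)F'(A')|^2\,d\mu=0. \]
So \(TT^*\) lies in the commutant \(M_\lambda\) of \(\lambda\) in \(M\), which is invariant under \(B\times G\).

Let \(y=\sum_i2^{-i}\alpha_{b_i}(TT^*)\) for a dense sequence \((b_i)\) in \(B\). Then \(z=E(y)\) is an integrable positive operator affiliated with \(M_\lambda^G\). Its support is \(B\)-invariant, hence equal to \(1\). Thus
\[ f\longmapsto z^{-1/2}\Big(\int f(s)\beta_s(y)\,ds\Big)z^{-1/2} \]
is a normalized equivariant measure on \(G\) with values in \(M_\lambda\). We obtain a position in \(M_\lambda\), with measure \(\iota'\), say.

Write \(\pi_{gx}=\alpha_g\pi\) for \(g\in H\). By the Bruhat decomposition, every point of \(\PP^{m-1}\) has the form \(gx\) with \(ga(t)g^{-1}\in B\). The measures \(\alpha_{ga(t_j)g^{-1}}\iota'\) then take values in \(M_\lambda\). By Lemma~\ref{lem:flags}, so does \(\pi_{gx}\).

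Hence \(\lambda\) commutes with \(\pi_p\) for every point \(p\), and so do all \(H\)-translates of \(\lambda\). The \(H_{m-1}\)-translates of \(\lambda\) generate the range of \(\Phi\). So \(\Phi\) commutes with every \(\pi_p\). In particular, the measures \(\pi_p\) commute with one another.

\subsubsection{The projective transformation}

We may now regard the \(\pi_p\) as equivariant maps \(z_p\colon\Omega\to\PP^{m-1}\) on one measure space. The set \(\{z_x=z_{x'}\}\) is invariant under \(S\times G\), and it is not conull because \(\mu\ne0\). So it is null.

On the joint spectrum of \(\Phi\) and the \(\pi_p\), formula~\eqref{eq:link} says \(A(z_{x'})=b\). Translating by \(H_x\), we see that \(A(z_p)\) is the image of \(p\) in \(\R^m/x\) for each \(p\neq x\). Translating by \(H\), we get the following for almost every point of \(\Omega\). The map \(p\mapsto z_p\) is injective on rational points, and for every rational \(p\), the map it induces on the lines through \(p\) is the restriction of a projective isomorphism \(\PP(\R^m/p)\to\PP(\R^m/z_p)\).

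Let \(p_0,\dots,p_m\) be a rational projective frame. The points \(z_{p_i}\) again form a projective frame, so there is a unique \(s\in G\) with \(sp_i=z_{p_i}\) for all \(i\). On the lines through \(p_i\), the maps induced by \(s\) and by \(z\) agree on a frame, so they agree. Every other point is the intersection of the lines joining it to the \(p_i\). Hence \(z_p=sp\) for all rational \(p\).

The resulting map \(s\colon\Omega\to G\) is \(G\)-equivariant and defines \(\Theta\). Since \(\alpha_h\pi_p=\pi_{hp}\), the required formula holds for \(h\in\SL_m(\mathbb Q)\), and by continuity for all \(h\in H\). Here \(\vartheta\) is the standard homomorphism, or its dual if we changed \(\beta\). This proves Theorem~\ref{thm:super}.

\section{Correspondences of lattices}\label{sec:lattices}

We turn to Theorem~\ref{thm:main}. Let \(H=H_n\) and \(G=\PGL_n(\R)\). We realize a nonzero weakly mixing right finite correspondence as \(\cH=p(\C^k\otimes\ell^2(\Lambda))\), where \(\Gamma\) acts by a homomorphism \(\rho\) to the unitary group of \(p\mathcal Np\) with \(\mathcal N=M_k(L(\Lambda))\). Put
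\[ M=\Ind_{\Gamma\times\Lambda}^{G^0\times G}B(\cH), \]
and let \(H\) act through the factor \(G^0=\PSL_n(\R)\).

\subsection{The algebra \(M\) is a system}\label{sec:S3}

Let \(d_0\) be the compression to \(\cH\) of the projection onto \(\C^k\otimes\delta_e\). It has finite rank, and its \(\Lambda\)-conjugates sum to \(1\). This equivariant measure on \(\Lambda\) induces a normalized equivariant measure on \(G\), which gives (S1). The algebra \(M^G=\Ind_\Gamma^{G^0}(p\mathcal Np)\) has an invariant trace because \(\Gamma\) is a lattice. This gives (S2). Note that \(M^{H\times G}\) is the commutant \(\mathcal C\) of \(\Gamma\times\Lambda\) on \(\cH\).

Suppose a measure \(\psi\) violates (S3) for some \(J\). By Howe--Moore, \(\psi(1)\in\mathcal C\). After cutting \(\cH\) by a spectral projection of \(\psi(1)\) and rescaling, we may assume that \(\psi\) is normalized. Let \(U=\Ind_\Gamma^{G^0}\rho\) act on \(\mathcal K=L^2(G^0/\Gamma,\cH)\), and let \(\mathcal A\) be the C\(^*\)-algebra generated by \(U(J)\) and \(L^\infty(G^0/\Gamma)\). Evaluating \(\psi\) at the identity of \(G\) gives a unital \(\Lambda\)-equivariant positive map \(C(G/P)\to B(\mathcal K)\) whose range commutes with \(\mathcal A\).

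The action of \(\Lambda\) on \(G/P\) is topologically amenable. So its full and reduced crossed products agree and are nuclear, and \(\Lambda\) is exact~\cite[Chapters~4 and~5]{BO}. Our map extends to a unital completely positive map from the crossed product to \(\mathcal A'\). Hence the product of \(\mathcal A\) with the right action of \(C^*_r(\Lambda)\) is continuous for the minimal tensor norm.

Exact C\(^*\)-algebras are locally reflexive~\cite[Chapter~9]{BO}. Thus the inclusion of any finite dimensional subspace of \(L(\Lambda)\) is a pointwise \(\sigma\)-weak limit of complete contractions into \(C^*_r(\Lambda)\). Since the right action is normal, continuity for the minimal norm extends to \(L(\Lambda)\). For the right action \(R\) of \(\mathcal N\) on \(\mathcal K^k=L^2(G^0/\Gamma,pL^2(\mathcal N))\), we therefore have
\begin{equation}\label{eq:min}
\Big\|\sum_ia_iR(y_i)\Big\|\le\Big\|\sum_ia_i\otimes y_i^{\mathrm{op}}\Big\|_{\min}\qquad(a_i\in\mathcal A,\ y_i\in\mathcal N).
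\end{equation}

Let \(h_1,\dots,h_8\) freely generate a discrete subgroup of \(J\). Write \(U(h)\xi(\omega)=\rho(c(h,\omega))\xi(h^{-1}\omega)\) with \(c(h,\omega)\in\Gamma\). Choose \(\Omega\subset G^0/\Gamma\) of probability at least \(\frac12\) on which the functions \(c(h_i,\cdot)\) take finitely many values, and consider the finite sum
\[ X=\sum_{i=1}^8\sum_{\gamma\in\Gamma}1_{\Omega\cap\{c(h_i,\cdot)=\gamma\}}\,U(h_i)\,R(\rho(\gamma)^*). \]
It maps the constant function \(p\) to \(8\cdot1_\Omega\,p\), so \(\|X\|\ge\sqrt{32}\). On the other hand, \eqref{eq:min} gives \(\|X\|\le\|\sum_iU'(h_i)\|\) for \(U'=\Ind_\Gamma^{G^0}(\rho\otimes\bar\rho)\).

By weak mixing, \(U'\) has no invariant vectors. As \(n\ge3\), the group \(J\) lies in a subgroup \(J\ltimes\R^2\) of \(H\), and \(\R^2\) has no invariant vectors by Howe--Moore. The restriction of such a representation to \(J\) is tempered~\cite[Section~V.3.3]{HT}. So Kesten's formula for the free group gives \(\|X\|\le2\sqrt7=\sqrt{28}\). This contradiction proves (S3).

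\subsection{Proof of part~\eqref{item:corr}}

We first show that \(\mathcal C\) is atomic. Otherwise, after passing to a subcorrespondence, \(\mathcal C\) contains unitaries \(w_j\) tending weakly to zero. Conjugation by \(w_j\) is a symmetry \(\theta_j\) commuting with \(H\). Since \(d_0\) has finite rank, we have \(w_jd_0w_j^*\to0\). So the position built from \(d_0\) satisfies \(\theta_j\iota(f)\to0\) for \(f\in C_c(G)\), contradicting Corollary~\ref{cor:degree}\,\eqref{item:tight}. Hence \(\cH\) is a direct sum of irreducible correspondences.

Suppose now that \(\cH\) is irreducible. Then \(M\) is ergodic, and Theorem~\ref{thm:super} provides \(\Theta\) and \(\vartheta\). The homomorphism \(\vartheta\) induces an automorphism of \(G^0\). Evaluating \(\Theta\) on \(C_0(G)\) at the identity of \(G^0\times G\) gives a sharp normalized measure on \(G\) with values in \(B(\cH)\). It is equivariant for the action
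\[ (\gamma,\lambda)\cdot s=\lambda s\vartheta(\gamma)^{-1}. \]

Let \(e\) be the projection belonging to a Borel fundamental domain of \(\Lambda\) in \(G\). Then \(\cH\cong\ell^2(\Lambda)\otimes e\cH\) as a representation of \(\Lambda\), so \(e\) has the finite rank \(\dim_\Lambda\cH\). The measure is thus carried by finitely many cosets \(\Lambda s\). By irreducibility, \(\Gamma\) permutes them transitively.

For an atom \(s\), put \(\delta(g)=s\vartheta(g)s^{-1}\). The stabilizer of \(\Lambda s\) in \(\Gamma\) is \(\Gamma_\delta\), which therefore has finite index. The stabilizer of \(s\) in \(\Gamma\times\Lambda\) is the graph of \(\delta\) over \(\Gamma_\delta\). It acts on the finite dimensional spectral subspace of \(s\) by a representation \(\sigma\), and \(\cH=\Ind_{\Gamma_\delta}^{\Gamma\times\Lambda}\sigma\) is arithmetic.

Finally, every irreducible summand has dimension at least one over \(\Lambda\), so a right finite correspondence has only finitely many of them.

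\subsection{Proof of parts~\eqref{item:index} and~\eqref{item:unital}}

An embedding as in part~\eqref{item:index} gives a weakly mixing correspondence \(\cH\) with \(\dim_\Lambda\cH=t\). By part~\eqref{item:corr}, the discrete group \(\Lambda\) contains a lattice \(\delta(\Gamma_\delta)\), necessarily with finite index. So \(\Lambda\) is a lattice, and \(L(\Lambda)\) is a factor by Borel density. An arithmetic correspondence has the dimensions
\[ \dim_\Lambda=[\Gamma:\Gamma_\delta]\dim\sigma,\qquad\dim_\Gamma=[\Lambda:\delta(\Gamma_\delta)]\dim\sigma. \]
Both are integers. Since \(\delta\) preserves Haar measure, the second is \(\covol(\Gamma)/\covol(\Lambda)\) times the first. The Jones index is \(\dim_\Gamma\cH\cdot\dim_\Lambda\cH\), and part~\eqref{item:index} follows.

In part~\eqref{item:unital}, we have \(\cH=\ell^2(\Lambda)\) and \(t=1\). So there is a single summand, \(\Gamma_\delta=\Gamma\), and \(\sigma\) is a character \(\chi\). The isomorphism of \(\cH\) with this arithmetic correspondence commutes with the right action of \(\Lambda\), so it is given by a unitary \(w\in L(\Lambda)\). This completes the proof of Theorem~\ref{thm:main}.

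\begin{remark}
Our argument needs the source and the target to have the same degree \(n\), since this is what confines the boundary limit to a projective space. It needs real scalars for the free action on pairs of horocycles. We leave open whether every embedding of \(L(\Gamma)\) into the von Neumann algebra of an arbitrary linear group comes from a virtual embedding of groups.
\end{remark}

\end{document}
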